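\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{proposition*}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SC}{\mathrm{SC}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Bor}{\mathbf{B}}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\defn}[1]{\textsl{#1}}
\newcommand{\para}[1]{\smallskip\noindent\underline{#1.}}

\title{Random pipe dreams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

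\begin{abstract}
We prove that the flip walk on the reduced pipe dreams of any permutation of~$[n]$ mixes in time polynomial in~$n$. We deduce fully polynomial randomized approximation schemes for the principal specialization of a Schubert polynomial and for the number of reduced words of a permutation, and we obtain rapid mixing of flips on $k$-triangulations for all~$k$. Following the model of the wiggly fan of Bapat and Pilaud, we straighten the weighted faces of a subword complex into a convex cone on which crossing numbers are convex functions. An isoperimetric inequality then bounds the expansion of the flip graph. The argument applies to all type~$A$ subword complexes on reduced words, with their natural root weights. Finally, we show that rapid mixing fails for non-reduced words.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is about the random generation of the reduced pipe dreams and of the reduced words of a given permutation.
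We realize the complex of pipe dreams as a convex cone, deduce that its flip graph has no bottleneck, and derive algorithms for sampling and counting.

\bigskip
\para{Combinatorics}
Fix a permutation~$w$ of~$[n]$.
A \defn{reduced pipe dream} of~$w$ is a filling of a staircase by crosses and elbows whose pipes realize~$w$ and pairwise cross at most once~\cite{BB93,FK96}.
Their number is the value~$\mathfrak{S}_w(1,\dots,1)$ of the Schubert polynomial, studied for instance in~\cite{Sta17,MPP19}.
It is given by a determinant for vexillary and for $321$-avoiding permutations~\cite{Wac85,BJS93}, but the general recursions take exponential time.
A \defn{flip} exchanges an elbow where two pipes touch with the cross of the same two pipes.
This raises two problems, which to our knowledge were both open.
Do random flips mix in polynomial time for every~$w$?
Can pipe dreams be sampled and approximately counted in polynomial time at all?

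The first problem has a long history for the permutation~$[1,n,n-1,\dots,2]$, whose pipe dreams encode the triangulations of a convex polygon.
Rapid mixing was proved in this case by M.~Molloy, B.~Reed and W.~Steiger~\cite{MRS99}, and the bound was successively lowered in~\cite{MT99,EF23,AFST26}.
Generalized associahedra are treated in~\cite{CDF24}.
Our bound is weaker for triangulations, but it holds for all permutations.

\begin{theorem*}
For any permutation~$w$ of~$[n]$, the flip graph on the reduced pipe dreams of~$w$ has edge expansion at least~$1/(4n^2)$, and the flip walk mixes in~$O(n^{10})$ steps.
\end{theorem*}

\para{Polyhedral geometry}
Our starting point is the wiggly fan of A.~Bapat and V.~Pilaud~\cite{BP24}.
They identify the weighted collections of compatible wiggly arcs with the points of a vector space, in such a way that the number of incompatibilities with any fixed arc is a convex function.
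They add up these functions to construct a polytope.
We keep the analogous functions separate, and use them to control the distance to the walls of the fan.
We work with the subword complexes of A.~Knutson and E.~Miller~\cite{KM04}, where the role of crossing numbers is played by the \defn{cut numbers} of the chambers of a wiring diagram.

\begin{theorem*}
The weighted faces of any type~$A$ subword complex on a reduced word are mapped onto a convex cone by a piecewise linear homeomorphism, which preserves volumes and makes all cut numbers convex.
\end{theorem*}

The coordinates come from the work of A.~Berenstein, S.~Fomin and A.~Zelevinsky~\cite{BFZ96,BZ01}, and the cone is a known string cone when the word has maximal length (see Remark~\ref{rem:credit}).
The idea of bounding a mixing time by the isoperimetry of a triangulated convex body goes back to the analysis of linear extensions by A.~Karzanov and L.~Khachiyan~\cite{KK91}.
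Our simplices are bent, and it is the convexity of the cut numbers that bounds their distortion.

\para{Random generation}
Since our class of complexes is stable under deletion of the last letter, sampling leads to counting.
We also reach the reduced words of a permutation, whose enumeration was initiated by R.~Stanley~\cite{Sta84}.

\begin{theorem*}
Given a permutation~$w$ of~$[n]$ and~$\eps>0$, randomized algorithms running in time polynomial in~$n$ and~$1/\eps$ can
\begin{itemize}
\item sample a reduced pipe dream, or a reduced word, of~$w$ within total variation distance~$\eps$ of the uniform distribution,
\item compute~$\mathfrak{S}_w(1,\dots,1)$, or the number of reduced words of~$w$, within a factor~$1\pm\eps$ with probability at least~$3/4$.
\end{itemize}
\end{theorem*}

\para{Further topics}
We then specialize to flips on the $k$-triangulations of a convex polygon, and on suitably weighted pointed pseudotriangulations of a planar point set.
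We conclude that some hypothesis on the word is necessary.

\begin{proposition*}
There are non-reduced words of length~$O(n^2)$ with a subword complex whose flip graph has edge expansion~$2^{-\Omega(n)}$.
\end{proposition*}

\section{Pipe dreams and subword complexes}
\label{sec:combinatorics}

This section presents subword complexes with their root weights (Section~\ref{subsec:subword}), and two families of functions on their weighted faces: the cut numbers (Section~\ref{subsec:cuts}) and the tropical flag minors (Section~\ref{subsec:minors}).
We write~$[k]:=\{1,\dots,k\}$ and~${]k,m]}:=\{k+1,\dots,m\}$.
We abbreviate~$S\cup\{a\}$ by~$Sa$, and the image of~$[k]$ under a permutation~$v$ by~$v[k]$.

\subsection{Subword complexes and their flip graphs}
\label{subsec:subword}

Denote by~$s_q$ the transposition~$(q\;\,q{+}1)$ of~$[m]$, by~$\ell(v)$ the length of a permutation~$v$, and by~$w_\circ$ the longest permutation.
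Fix a word~$Q:=(q_1,\dots,q_M)$ on~$[m-1]$, and let~$\sigma_j:=s_{q_1}\cdots s_{q_j}$.
Except in Section~\ref{subsec:nonreduced}, we assume that~$Q$ is reduced.

We picture~$Q$ as a wiring diagram, in which the wire at level~$k$ at time~$j$ is~$\sigma_j(k)$.
The $j$th letter exchanges the wires
\[
a_j:=\sigma_{j-1}(q_j) \quad < \quad b_j:=\sigma_{j-1}(q_j+1).
\]
As two wires cross at most once, $a_j$ is below~$b_j$ at all times before~$j$, and above~$b_j$ from time~$j$ on.

\begin{definition}[\cite{KM04}]
Let~$w$ be a permutation having a reduced word among the subwords of~$Q$.
The faces of the \defn{subword complex}~$\SC(Q,w)$ are the sets~$F\subseteq[M]$ such that the letters outside~$F$ contain a reduced word of~$w$.
All its facets have~$d:=M-\ell(w)$ elements.
Two distinct facets are related by a \defn{flip} if~$F\ssm\{j\}=F'\ssm\{j'\}$ for some~$j\in F$ and~$j'\in F'$.
The facet~$F'$ is then determined by~$F$ and~$j$.
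\end{definition}

We discard the trivial case~$d=0$.

\begin{definition}
A vector~$\tau\in\R^m$ is \defn{admissible} if the \defn{root weights}~$\omega_j:=\tau_{b_j}-\tau_{a_j}$ are positive for all~$j\in[M]$.
It defines a partition function and a probability distribution on the facets by
\[
Z(Q,w):=\sum_{F}\prod_{j\notin F}\omega_j
\qquad\text{and}\qquad
\pi(F):=\frac{1}{Z(Q,w)}\prod_{j\notin F}\omega_j .
\]
We denote by~$R:=\omega_{\max}/\omega_{\min}$ the ratio between the largest and the smallest root weight.
\end{definition}

The sum~$Z(Q,w)$ is the one appearing in S.~Billey's formula for localizations of Schubert classes~\cite{Bil99}.
Our main example is the following.

\begin{example}
\label{exm:pipeDreams}
Let~$m=2n$.
Write the letter~$r+c-1$ in the cell~$(r,c)$ of an $n\times n$ grid, and let~$Q$ be obtained by reading the rows from top to bottom, each from right to left.
The cell~$(r,c)$ exchanges the wires~$c$ and~$n+r$, so that~$Q$ is reduced.
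For a permutation~$w$ of~$[n]\subseteq[2n]$, the complements of the facets of~$\SC(Q,w)$ are the sets of crosses of the reduced pipe dreams of~$w$.
If~$\tau_c=\zeta_c$ and~$\tau_{n+r}=\xi_r$, then the cell~$(r,c)$ has weight~$\xi_r-\zeta_c$, and~$Z(Q,w)$ is the double Schubert polynomial~$\mathfrak{S}_w(\xi;\zeta)$~\cite{BJS93,FK96}.
For~$\xi=(1,\dots,1)$ and~$\zeta=0$, all weights are~$1$ and~$\pi$ is uniform.
\end{example}

\subsection{Weighted faces and cut numbers}
\label{subsec:cuts}

We now allow real multiplicities on the elements of a face.

\begin{definition}
A \defn{weighted face} is a vector~$x\in\R_{\ge0}^M$ whose support is a face of~$\SC(Q,w)$.
We denote by~$K$ the set of weighted faces. It is the union of the orthants~$\R_{\ge0}^F$ over all facets~$F$.
\end{definition}

\begin{definition}
The \defn{chambers} of~$Q$ are the sets~$\sigma_j[k]$ for~$0\le j\le M$ and~$0\le k\le m$.
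For a chamber~$S$ and~$x\in\R^M$, the \defn{cut number} and the \defn{directed cut number} are
\[
\kappa_S(x):=\sum_{|\{a_j,b_j\}\cap S|=1}x_j
\qquad\text{and}\qquad
h_S(x):=\sum_{a_j\in S,\;b_j\notin S}x_j .
\]
For any~$\tau\in\R^m$, we also define~$\lambda_\tau(x):=\sum_j(\tau_{b_j}-\tau_{a_j})\,x_j$.
\end{definition}

\begin{lemma}
\label{lem:cuts}
Denote by~$\mathbf{1}_S$ the indicator vector of~$S$. Then
\begin{enumerate}[(i)]
\item $\lambda_\tau=\sum_{k\in[m-1]}(\tau_{k+1}-\tau_k)\,h_{[k]}$ and~$\kappa_S=2h_S+\lambda_{\mathbf{1}_S}$,
\item for~$j\in[M]$, if~$S:=\sigma_j[q_j-1]$, $a:=a_j$ and~$b:=b_j$, then~$S,Sa,Sb,Sab$ are chambers and
\[
x_j=h_{Sa}+h_{Sb}-h_S-h_{Sab}=\big(\kappa_{Sa}+\kappa_{Sb}-\kappa_S-\kappa_{Sab}\big)/2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Compare the coefficients of each~$x_i$.
In~(ii), these coefficients cancel unless~$\{a_i,b_i\}=\{a,b\}$, which only happens for~$i=j$.
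\end{proof}

\subsection{Flag minors}
\label{subsec:minors}

For positive reals~$t_1,\dots,t_M$, consider the $m\times m$ upper unitriangular matrices
\[
u_j:=(\mathrm{Id}+t_1E_{q_1,q_1+1})\cdots(\mathrm{Id}+t_jE_{q_j,q_j+1})
\qquad\text{and}\qquad u:=u_M,
\]
where~$E_{q,q+1}$ is a matrix unit.
For~$J\subseteq[m]$ with~$|J|=k$, the \defn{flag minor}~$\Delta_J$ is the minor of~$u$ with rows~$[k]$ and columns~$J$.
Right multiplication by~$\mathrm{Id}+tE_{q,q+1}$ adds~$t\Delta_{s_q(J)}$ to~$\Delta_J$ if~$q+1\in J$ and~$q\notin J$, and preserves~$\Delta_J$ otherwise.

Say that a set of positions~$X\subseteq[M]$ \defn{leads to}~$J$ if the following holds. Start from~$[k]$ and read the letters of~$X$ in order; each letter~$q$ must find~$q$ but not~$q+1$ in the current set, and replaces~$q$ by~$q+1$; the final set must be~$J$.
Then~$\Delta_J$ is the sum of~$\prod_{j\in X}t_j$ over all~$X$ leading to~$J$.

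\begin{definition}
The \defn{tropical flag minor}~$p_J(x)$ is the minimum of~$\sum_{j\in X}x_j$ over all~$X$ leading to~$J$. It is~$+\infty$ if there is no such~$X$.
\end{definition}

We use two classical facts on the Bruhat order.
First, the products of the subwords of any word form a lower interval~$[\mathrm{id},\delta]$, and each of them has a reduced word among these subwords~\cite[Sect.~3]{KM04}. If the word is reduced, then~$\delta$ is its product.
Second, $v\le v'$ if and only if~$v^{-1}[k]\le v'^{-1}[k]$ for all~$k$, where sets are sorted and compared componentwise~\cite[Chap.~2]{BjB05}.

\begin{lemma}
\label{lem:minors}
The tropical flag minors satisfy the following.
\begin{enumerate}[(i)]
\item A vector~$x\in\R_{\ge0}^M$ belongs to~$K$ if and only if~$p_{w^{-1}[k]}(x)=0$ for all~$k$.
\item We have~$p_{\sigma_M^{-1}[k]}=h_{[k]}$ for all~$k$.
\end{enumerate}
\end{lemma}

\begin{proof}
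(i) Let~$Y$ be the set of positions where~$x$ vanishes.
Assume that~$Y$ contains a reduced word of~$w$, and follow the levels of the wires~$1,\dots,k$ in the wiring diagram of that word.
This set of levels goes from~$[k]$ to~$w^{-1}[k]$, and each letter~$q$ which changes it replaces~$q$ by~$q+1$.
These letters lead to~$w^{-1}[k]$, so that~$p_{w^{-1}[k]}(x)=0$.

Conversely, assume that for each~$k$ some subset of~$Y$ leads to~$w^{-1}[k]$.
Its product~$v_k$ satisfies $w^{-1}[k]=v_k^{-1}[k]\le\delta^{-1}[k]$, where~$\delta$ is the largest product of a subword of~$Y$.
Hence~$w\le\delta$, and~$Y$ contains a reduced word of~$w$.

(ii) We show by induction on~$M$ that~$\Delta_J$ is the product of the~$t_j$ with~$a_j\le k<b_j$, where~$J:=\sigma_M^{-1}[k]$.
Let~$J':=\sigma_{M-1}^{-1}[k]$.
If~$a_M\le k<b_M$, then~$J$ is obtained from~$J'$ by replacing~$q_M$ by~$q_M+1$.
As~$J\not\le J'$, no subset of~$[M-1]$ leads to~$J$, so that~$\Delta_J(u_M)=t_M\Delta_{J'}(u_{M-1})$.
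Otherwise~$J=J'$ contains both or none of~$q_M$ and~$q_M+1$, so that~$\Delta_J(u_M)=\Delta_{J'}(u_{M-1})$.
\end{proof}

\section{String coordinates and convex realization}
\label{sec:geometry}

The set~$K$ is a union of coordinate orthants, and it is not convex as soon as there are two facets.
We now describe the changes of coordinates that we allow (Section~\ref{subsec:charts}), construct one for the reduced words of~$w_\circ$ (Section~\ref{subsec:longest}), and take links to straighten~$K$ for any reduced word (Section~\ref{subsec:realization}).

\subsection{Charts and links}
\label{subsec:charts}

Let~$V$ be a vector space of dimension~$M$ with a lattice~$\Lambda$.
A \defn{chart} is a homeomorphism~$g:\R^M\to V$ which, on each maximal cone of some complete polyhedral fan, agrees with a linear map sending~$\Z^M$ onto~$\Lambda$.
A function~$f$ on~$\R^M$ is \defn{$g$-convex} (resp.~\defn{$g$-concave}, resp.~\defn{$g$-linear}) if~$f\circ g^{-1}$ is convex (resp.~concave, resp.~linear).
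Convex functions may take the value~$+\infty$.

\begin{lemma}
\label{lem:link}
For any chart~$g$ on~$\R^M$, there is a chart~$g'$ on~$\R^{M-1}$ with the following property.
If~$f$ is $g$-convex, and if there is a constant~$c$ such that~$f(s,x')=f'(x')$ whenever~$s>c\|x'\|$, then~$f'$ is $g'$-convex.
\end{lemma}

\begin{proof}
Refine the fan of~$g$ so that the first basis vector~$e_1$ spans a ray, and let~$v:=g(e_1)$.
The images of the cones under~$g$ form a complete fan of~$V$.
The cones containing~$e_1$ project to a complete fan of~$\R^M/\R e_1=\R^{M-1}$, and their images project to a complete fan of~$V':=V/\R v$.
The linear maps defining~$g$ on these cones all send~$e_1$ to~$v$.
They thus induce an isomorphism~$g'$ between the two projected fans, which is a chart for the lattice~$\Lambda/\Z v$.

Increasing~$c$, we can assume that the open cone~$U:=\{(s,x')\mid s>c\|x'\|\}$ only meets cones containing~$e_1$.
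Then~$g(s,x')$ projects to~$g'(x')$ for all~$(s,x')\in U$.
Since~$g(U)$ is an open cone containing~$v$, any segment of~$V'$ lifts to a segment in~$g(U)$: lift it arbitrarily and add a large multiple of~$v$.
Along this lift, $f\circ g^{-1}$ takes the same values as~$f'\circ g'^{-1}$ along the original segment.
\end{proof}

\subsection{String coordinates}
\label{subsec:longest}

Assume in this subsection that~$\sigma_M=w_\circ$.
Then every permutation has a reduced word in~$Q$, so that all flag minors are positive by the proof of Lemma~\ref{lem:minors}\,(i).
Choose a second reduced word~$(r_1,\dots,r_M)$ of~$w_\circ$ which begins with a reduced word of~$w^{-1}$, and let~$\rho_j:=s_{r_1}\cdots s_{r_j}$.

\begin{definition}
For~$j\in[M]$, let
\[
y_j:=\Delta_{\rho_j[r_j]}\big/\Delta_{\rho_{j-1}[r_j]}
\qquad\text{and}\qquad
g_j:=p_{\rho_j[r_j]}-p_{\rho_{j-1}[r_j]} .
\]
We call~$g:=(g_1,\dots,g_M):\R^M\to\R^M$ the \defn{string coordinates}.
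We also let~$L:=L_1\cdots L_M$, where~$L_j$ is the identity matrix except for the block~$\left(\begin{smallmatrix}y_j&0\\1&1/y_j\end{smallmatrix}\right)$ in the rows and columns~$r_j$ and~$r_j+1$.
\end{definition}

\begin{example}
Let both words be~$(1,2,1)$, and let~$w=s_1$. Then
\[
g(x)=\big(\min(x_1,x_3),\;x_2+x_3,\;x_1+x_2-\min(x_1,x_3)\big).
\]
The set~$K$ consists of the two quadrants~$x_1=0$ and~$x_3=0$, which~$g$ unfolds onto~$\{0\}\times\R_{\ge0}^2$.
On~$K$, the cut number~$\kappa_{\{2\}}=x_1+x_3$ equals~$|g_2-g_3|$.
\end{example}

All minors of~$L_j$ belong to~$\{0,1,y_j,1/y_j\}$.
By the Cauchy--Binet formula, all minors of~$L$ are thus Laurent polynomials in~$y$ with nonnegative coefficients.
The next two lemmas recover~$t$ and~$u$ from these minors.
We identify a permutation~$v$ with the matrix sending~$e_k$ to~$e_{v(k)}$.

\begin{lemma}
\label{lem:elimination}
The matrix~$u^{-1}Lw_\circ$ is lower triangular, with diagonal entries~$\pm1$.
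\end{lemma}

\begin{proof}
For~$I\subsetneq[m]$ with~$|I|=k-1$, define a row vector~$\beta_I$ as follows: its $c$th entry is the determinant of the first $k$ rows of~$u$ in the columns of~$I$, taken in increasing order and followed by the column~$c$.
Then~$\beta_I$ is a linear combination of the first $k$ rows of~$u$.
It vanishes on~$I$, and its entry at~$c\notin I$ is~$(-1)^{|I\cap\,]c,m]|}\Delta_{Ic}$.
For~$a<b$ outside~$I$, we have
\begin{equation}
\label{eq:threeTerms}
\Delta_{Ib}\,\beta_{Ia}=\Delta_{Ia}\,\beta_{Ib}+\Delta_{Iab}\,\beta_I .
\end{equation}
Indeed, both sides are combinations of the first~$k+1$ rows of~$u$, they agree in the columns of~$Iab$, and~$\Delta_{Iab}\ne0$.

Let~$B_j$ be the matrix whose $k$th row is~$\beta_{\rho_j[k-1]}/\Delta_{\rho_j[k]}$ for all~$k$.
The matrices~$B_{j-1}$ and~$B_j$ only differ in the rows~$r_j$ and~$r_j+1$.
Applying~\eqref{eq:threeTerms} to~$I=\rho_j[r_j-1]$, $a=\rho_{j-1}(r_j)$ and~$b=\rho_{j-1}(r_j+1)$ gives~$B_{j-1}=L_jB_j$.
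As~$B_0=u$, we get~$u=LB_M$.
The $k$th row of~$B_M$ vanishes in the last~$k-1$ columns, and is~$\pm1$ in the column~$m+1-k$.
Hence~$w_\circ B_M$ is lower triangular with diagonal entries~$\pm1$, and so is its inverse~$u^{-1}Lw_\circ$.
\end{proof}

\begin{lemma}
\label{lem:ansatz}
The minors of~$L$ satisfy the following.
\begin{enumerate}[(i)]
\item For any chamber~$S$ with~$|S|=k$, the minor of~$L$ with rows~$]k,m]$ and columns~$[m]\ssm S$ is the product of the~$t_i^{-1}$ with~$a_i\in S$ and~$b_i\notin S$.
\item Each entry of~$u$ above the diagonal is a minor of~$L$, up to sign.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let~$\Bor$ be the group of invertible lower triangular matrices.
Recall from the Bruhat decomposition that the double cosets~$\Bor v\Bor$ are disjoint, and that~$\Bor v\Bor s_q\Bor=\Bor vs_q\Bor$ if~$\ell(vs_q)>\ell(v)$.
Moreover, $\Bor\cup\Bor s_q\Bor$ is the group of invertible matrices which vanish above the diagonal except possibly at~$(q,q+1)$.
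In particular, $u_j\in\Bor\sigma_j\Bor$.

We first show by decreasing induction that~$D_j:=u_j^{-1}L\sigma_j$ belongs to~$\Bor$.
For~$j=M$, this is Lemma~\ref{lem:elimination}.
Assume that~$D_j\in\Bor$ and let~$q:=q_j$.
Then~$D_{j-1}=(\mathrm{Id}+t_jE_{q,q+1})D_js_q$ lies in~$\Bor\cup\Bor s_q\Bor$.
If it were in~$\Bor s_q\Bor$, then~$L\sigma_{j-1}=u_{j-1}D_{j-1}$ would be in~$\Bor\sigma_j\Bor$, which is impossible since~$L\in\Bor$.

We now compute the diagonal of~$D_j$.
From~$D_{j-1}$ to~$D_j$, the diagonal only changes inside the block with rows and columns~$q$ and~$q+1$, which transforms as
\[
\begin{pmatrix}\alpha&0\\ \gamma&\delta\end{pmatrix}
\longmapsto
\begin{pmatrix}-t_j\delta&\alpha-t_j\gamma\\ \delta&\gamma\end{pmatrix}.
\]
As~$D_j\in\Bor$, we have~$\gamma=\alpha/t_j$.
Attach the $k$th diagonal entry of~$D_j$ to the wire~$\sigma_j(k)$.
The $j$th letter thus divides the entry of~$a_j$ by~$t_j$ and multiplies the entry of~$b_j$ by~$-t_j$.
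Since all entries are~$\pm1$ at time~$M$, the entry of the wire~$c$ at time~$j$ is
\[
\pm\prod_{i>j,\;a_i=c}t_i\prod_{i>j,\;b_i=c}t_i^{-1}.
\]

Let~$S=\sigma_j[k]$.
As~$u_j$ is upper unitriangular, the matrices~$L\sigma_j=u_jD_j$ and~$D_j$ have the same principal minor on~$]k,m]$.
Up to sign, the minor of the statement is therefore the product of the entries of the wires~$c\notin S$ at time~$j$.
For~$i>j$, the wire~$a_i$ is below~$b_i$ at time~$j$, so that~$t_i$ has exponent~$-1$ in this product if~$a_i\in S$ and~$b_i\notin S$, and exponent~$0$ otherwise.
For~$i\le j$, the wire~$a_i$ is above~$b_i$, so that we cannot have~$a_i\in S$ and~$b_i\notin S$.
Finally, the sign is positive since all minors of~$L$ are nonnegative.

(ii) For~$i<k$, the entry~$(i,k)$ of~$u$ equals the minor of~$u$ with rows~$\{i\}\cup{]k,m]}$ and columns~$]k-1,m]$.
By Lemma~\ref{lem:elimination}, this is up to sign the same minor of~$Lw_\circ=uD_M$.
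\end{proof}

\subsection{Convex realization}
\label{subsec:realization}

We return to an arbitrary reduced word~$Q$.

\begin{theorem}
\label{thm:realization}
There is a chart~$g$ on~$\R^M$ such that
\begin{itemize}
\item $C:=g(K)$ is a convex cone of dimension~$d$, and~$g:K\to C$ preserves $d$-dimensional volumes,
\item the function~$\lambda_\tau$ is $g$-linear for any~$\tau\in\R^m$,
\item the cut number~$\kappa_S$ is $g$-convex for any chamber~$S$.
\end{itemize}
\end{theorem}

Here, the volume on the linear span~$W$ of~$C$ is normalized by the lattice~$\Lambda\cap W$.
We deduce Theorem~\ref{thm:realization} from a statement which is better suited to induction.

\begin{lemma}
\label{lem:chart}
There is a chart~$g$ on~$\R^M$ such that
\begin{enumerate}[(a)]
\item $h_S$ is $g$-convex for any chamber~$S$,
\item $p_J$ is $g$-concave whenever it is finite,
\item $g(\R_{\ge0}^M)$ is convex,
\item $p_{w^{-1}[k]}$ is $g$-linear for any~$k$.
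\end{enumerate}
\end{lemma}

\begin{proof}
We treat the reduced words of~$w_\circ$ first, and then remove letters from the left.

\para{The longest permutation}
Let~$g$ be the string coordinates.
Given~$x\in\R^M$, substitute~$t_j=\eps^{x_j}$ and let~$\eps\to0^+$.
Then~$y_j$ is equivalent to a positive constant times~$\eps^{g_j(x)}$.
As the minors of~$L$ have nonnegative coefficients, Lemma~\ref{lem:ansatz}\,(i) gives~$h_S=H_S\circ g$, where~$H_S$ is a maximum of finitely many integer linear forms.
By Lemma~\ref{lem:cuts}\,(ii), there is thus a continuous map~$\Psi$, with finitely many integer linear pieces, such that~$\Psi\circ g=\mathrm{id}$.

In particular~$g$ is injective, so that its image is open by invariance of domain.
This image is also closed, as it is the set of fixed points of~$g\circ\Psi$.
Hence~$g$ is a homeomorphism with inverse~$\Psi$.
Choose a fan such that~$g$ is linear on each cone and~$\Psi$ is linear on its image.
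On each maximal cone, the two integer matrices are inverse to each other.
Therefore~$g$ is a chart, and (a) holds.

By Lemma~\ref{lem:ansatz}\,(ii), the flag minor~$\Delta_J$ is a Laurent polynomial in~$y$.
When~$g(x)$ avoids finitely many hyperplanes, a single monomial of this polynomial dominates as~$\eps\to0^+$.
Hence~$p_J(x)$ is the minimum of~$\langle\nu,g(x)\rangle$ over the exponent vectors~$\nu$ of these monomials.
This equality extends to all~$x$ by continuity, which proves~(b).
The same argument applies to the entry~$(k,k+1)$ of~$u$, which is~$\sum_{q_j=k}t_j$.
It shows that~$\min\{x_j\mid q_j=k\}$ is $g$-concave for all~$k$, which proves~(c).

Finally, since~$p_{[k]}=0$ and~$\rho_{\ell(w)}=w^{-1}$, the sum of the~$g_j$ with~$j\le\ell(w)$ and~$r_j=k$ telescopes to~$p_{w^{-1}[k]}$. This proves~(d).

\para{Removing the first letter}
Any reduced word is a suffix of a reduced word of~$w_\circ$.
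It thus suffices to pass from~$Q$ to~$Q':=(q_2,\dots,q_M)$, assuming that~$Q'$ still contains a reduced word of~$w$.
We use the chart~$g'$ of Lemma~\ref{lem:link}, and mark with a prime the functions defined by~$Q'$.

Up to relabelling the wires by~$s_{q_1}$, the chambers of~$Q'$ are the chambers~$S=\sigma_j[k]$ of~$Q$ with~$j\ge1$.
As~$a_1$ is above~$b_1$ at these times, we have~$h_S(s,x')=h'_S(x')$, which gives~(a).
If~$p'_J$ is finite, then~$p_J(s,x')=p'_J(x')$ for~$s>2\|x'\|_1$.
Applying Lemma~\ref{lem:link} to~$-p_J$ gives~(b), and applying it to~$\pm p_{w^{-1}[k]}$ gives~(d).
For~(c), we apply it to the function which is~$0$ on~$\R_{\ge0}^M$ and~$+\infty$ elsewhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realization}]
Take the chart of Lemma~\ref{lem:chart}.
By Lemma~\ref{lem:minors}\,(i) and properties (c) and~(d), the cone~$C$ is the intersection of a convex set with a linear subspace.
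It has the same dimension~$d$ as~$K$.
On each $d$-dimensional linear piece of an orthant~$\R_{\ge0}^F$, the chart agrees with a lattice isomorphism sending~$\R^F$ onto~$W$, hence~$\Z^F$ onto~$\Lambda\cap W$.
It therefore preserves volumes.

By Lemma~\ref{lem:minors}\,(ii) and properties (a) and~(b), each~$h_{[k]}$ is both $g$-convex and $g$-concave.
As it vanishes at the origin, it is $g$-linear.
The last two assertions now follow from~(a) and Lemma~\ref{lem:cuts}\,(i).
\end{proof}

\begin{remark}
\label{rem:credit}
The algebra of Section~\ref{subsec:longest} is classical.
Up to conventions, $g$ is the transition from Lusztig parameters to string parameters computed in~\cite{BZ01}, and Lemma~\ref{lem:ansatz} is a form of the Chamber Ansatz of~\cite{BFZ96}.
When~$\sigma_M=w_\circ$, the cone~$C$ is the string cone of a Demazure crystal~\cite{Kas93,Lit98}.
Unions of faces indexed by reduced subwords also appear in the degenerations of~\cite{KoM05,MG08}.
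We gave direct proofs because we need real points, all reduced words, and the convexity of the cut numbers.
\end{remark}

\section{Expansion and random generation}
\label{sec:random}

We now apply an isoperimetric inequality to the cone of Theorem~\ref{thm:realization} (Section~\ref{subsec:expansion}), and draw the consequences for the flip walk (Section~\ref{subsec:walk}) and for counting (Section~\ref{subsec:counting}).
Throughout, $\tau$ is admissible.

\subsection{Expansion of the flip graph}
\label{subsec:expansion}

For a set~$\cA$ of facets, denote by~$\partial\cA$ the set of pairs~$(F,j)$ such that~$F\in\cA$ and the flip of~$j$ in~$F$ exists and is not in~$\cA$.

\begin{theorem}
\label{thm:expansion}
Any set~$\cA$ of facets of~$\SC(Q,w)$ satisfies
\[
\sum_{(F,j)\in\partial\cA}\pi(F)\,\omega_j\;\ge\;\frac{\omega_{\min}}{2d}\,\pi(\cA)\big(1-\pi(\cA)\big).
\]
\end{theorem}

Consider two interior points~$\eta,\theta$ of a convex body~$P$, and let~$\eta',\theta'$ be the endpoints of the chord through them, in the order~$\eta',\eta,\theta,\theta'$.
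Their \defn{cross-ratio distance} is
\[
\mathrm{cr}(\eta,\theta):=\frac{\|\theta-\eta\|\,\|\theta'-\eta'\|}{\|\eta-\eta'\|\,\|\theta'-\theta\|}.
\]
We need the following inequality of L.~Lov\'asz.

\begin{proposition}[\cite{Lov99}]
\label{prop:Lovasz}
Let~$\mu$ be the uniform probability measure on a convex body~$P$, whose interior is partitioned into measurable sets~$P_1,P_2,P_3$.
If~$\mathrm{cr}(\eta,\theta)\ge\eps$ for all~$\eta\in P_1$ and~$\theta\in P_2$, then~$\mu(P_3)\ge\eps\,\mu(P_1)\,\mu(P_2)$.
\end{proposition}

This distance is well adapted to convex functions.

\begin{lemma}
\label{lem:Lipschitz}
Any convex function~$f:P\to[0,1]$ satisfies~$|f(\theta)-f(\eta)|\le\mathrm{cr}(\eta,\theta)$.
\end{lemma}

\begin{proof}
By convexity, $f(\theta)-f(\eta)\le\frac{\|\theta-\eta\|}{\|\theta'-\eta\|}\big(f(\theta')-f(\eta)\big)\le\frac{\|\theta-\eta\|}{\|\theta'-\theta\|}\le\mathrm{cr}(\eta,\theta)$.
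The other inequality is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:expansion}]
Rescale~$\tau$ so that~$\omega_{\min}=1$.
For a facet~$F$, consider the simplex
\[
T_F:=\{x\in\R_{\ge0}^F\mid\lambda_\tau(x)\le1\}.
\]
Its volume~$\frac1{d!}\prod_{j\in F}\omega_j^{-1}$ is proportional to~$\pi(F)$.
By Theorem~\ref{thm:realization}, the union~$P$ of the sets~$g(T_F)$ is a convex body of dimension~$d$, and~$\mu(g(T_F))=\pi(F)$.
These sets only overlap in measure zero.

On each~$T_F$ we have~$0\le\kappa_S\le\sum_jx_j\le1$.
The cut numbers thus define convex functions from~$P$ to~$[0,1]$.
By Lemmas~\ref{lem:cuts}\,(ii) and~\ref{lem:Lipschitz}, any two interior points~$g(x)$ and~$g(x')$ of~$P$ satisfy
\begin{equation}
\label{eq:Lipschitz}
|x_j-x'_j|\le2\,\mathrm{cr}\big(g(x),g(x')\big)\qquad\text{for all }j\in[M].
\end{equation}

For~$\eps>0$, partition the interior of~$P$ as follows:
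$P_2$ consists of the points lying in~$g(T_{F'})$ for some~$F'\notin\cA$,
$P_1$ of the points at cross-ratio distance at least~$\eps$ from all points of~$P_2$,
and $P_3$ of the remaining points.
By~\eqref{eq:Lipschitz}, if~$g(x)\in P_3$, then there are~$F\in\cA$ and~$F'\notin\cA$ such that~$x\in T_F$ and~$x_j\le2\eps$ for all~$j\in F\ssm F'$.
There are two cases.
\begin{itemize}
\item If~$F\ssm F'=\{j\}$, then~$(F,j)\in\partial\cA$. For small~$\eps$, the proportion of~$T_F$ where~$x_j\le2\eps$ is $1-(1-2\eps\omega_j)^d\le2\eps d\,\omega_j$.
\item If~$|F\ssm F'|\ge2$, then two coordinates of~$x$ in~$F$ are at most~$2\eps$. This happens on a proportion~$O(\eps^2)$ of~$T_F$.
\end{itemize}
With Proposition~\ref{prop:Lovasz}, we obtain
\[
\eps\,\big(\pi(\cA)-\mu(P_3)\big)\big(1-\pi(\cA)\big)\;\le\;\mu(P_3)\;\le\;2\eps d\sum_{(F,j)\in\partial\cA}\pi(F)\,\omega_j+O(\eps^2).
\]
Dividing by~$\eps$ and letting~$\eps\to0$ concludes the proof.
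\end{proof}

\subsection{The flip walk}
\label{subsec:walk}

\begin{definition}
A step of the \defn{flip walk} from a facet~$F$ picks~$j\in F$ uniformly. If~$j$ can be flipped, it is flipped with probability~$\omega_j/(2\omega_{\max})$. In all other cases the walk stays at~$F$.
\end{definition}

This walk is lazy.
It is reversible with respect to~$\pi$, since~$\pi(F)\,\omega_j$ only depends on~$F\ssm\{j\}$.

\begin{theorem}
\label{thm:mixing}
The flip walk has spectral gap at least~$1/(128R^2d^4)$.
From any initial facet, it is within total variation distance~$\eps$ of~$\pi$ after~$\big\lceil128R^2d^4\big(M\log(2R)+\log(1/\eps)\big)\big\rceil$ steps.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:expansion}, the stationary flow out of any set~$\cA$ with~$\pi(\cA)\le1/2$ is at least
\[
\frac{1}{2d\,\omega_{\max}}\cdot\frac{\omega_{\min}}{4d}\,\pi(\cA).
\]
The conductance is thus~$\Phi\ge1/(8Rd^2)$.
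A lazy reversible chain has spectral gap~$\gamma\ge\Phi^2/2$, and is $\eps$-close to~$\pi$ after~$\lceil\gamma^{-1}\log(1/(\eps\pi_{\min}))\rceil$ steps~\cite[Chap.~12--13]{LP17}.
Finally, there are at most~$2^M$ facets, so that~$\pi_{\min}\ge(2R)^{-M}$.
\end{proof}

Recall that the \defn{edge expansion} of a graph is the minimum of~$|\partial\cA|/|\cA|$ over the nonempty sets~$\cA$ containing at most half of the vertices.

\begin{corollary}
\label{coro:pipeDreams}
For any permutation~$w$ of~$[n]$, the flip graph on the reduced pipe dreams of~$w$ has edge expansion at least~$1/(4n^2)$, and the flip walk is $\eps$-close to uniform after~$O\big(n^{10}+n^8\log(1/\eps)\big)$ steps.
\end{corollary}

\begin{proof}
Apply Theorems~\ref{thm:expansion} and~\ref{thm:mixing} to Example~\ref{exm:pipeDreams}, where~$R=1$ and~$d\le M=n^2$.
\end{proof}

\subsection{Approximate counting}
\label{subsec:counting}

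To \defn{approximate} a number means to compute it within a factor~$1\pm\eps$ with probability at least~$3/4$.

\begin{theorem}
\label{thm:counting}
For rational~$\tau$, the number~$Z(Q,w)$ can be approximated in time polynomial in~$m$, $R$, $1/\eps$ and the bit size of~$\tau$.
In particular, for a permutation~$w$ of~$[n]$ and positive integers~$\xi_1,\dots,\xi_n$, the value~$\mathfrak{S}_w(\xi_1,\dots,\xi_n)$ can be approximated in time polynomial in~$n$, $\max_i\xi_i$ and~$1/\eps$.
\end{theorem}

\begin{proof}
We use the reduction from counting to sampling of~\cite{JVV86}.
Let~$Q^-:=(q_1,\dots,q_{M-1})$, whose root weights are~$\omega_1,\dots,\omega_{M-1}$.
When they are nonzero, the probabilities of the events~$M\in F$ and~$M\notin F$ under~$\pi$ are respectively
\[
Z(Q^-,w)\big/Z(Q,w)
\qquad\text{and}\qquad
\omega_M\,Z(Q^-,ws_{q_M})\big/Z(Q,w).
\]
By Theorem~\ref{thm:mixing} and Hoeffding's inequality, polynomially many runs of the flip walk estimate both within an additive error~$\eps/(10M)$, with probability at least~$1-1/(4M)$.
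The larger estimate is at least~$1/2$, so that its relative error is at most~$\eps/(5M)$.
We divide by this estimate, and continue with the corresponding instance on~$Q^-$, keeping the same accuracy.
After at most~$M$ rounds we reach an instance with~$d=0$, whose partition function is the product of its weights.
The last assertion follows from Example~\ref{exm:pipeDreams}.
\end{proof}

\begin{corollary}
\label{coro:words}
In time polynomial in~$n$ and~$1/\eps$, one can approximate the number of reduced words of a permutation~$w$ of~$[n]$, and sample one of them within total variation distance~$\eps$ of uniform.
\end{corollary}

\begin{proof}
Let~$\ell:=\ell(w)\ge1$ and~$r\ge\ell$, and consider~$w':=[1,\dots,r,r+w(1),\dots,r+w(n)]$.
By Example~\ref{exm:pipeDreams}, a reduced pipe dream of~$w'$ consists of a reduced word~$(c_1,\dots,c_\ell)$ of~$w$ together with rows~$1\le i_1\le\dots\le i_\ell$, such that~$i_j\le c_j+r$ for all~$j$, and~$i_j<i_{j+1}$ whenever~$c_j<c_{j+1}$.
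Each reduced word thus arises from at least~$\binom r\ell$ and at most~$\binom{r+n+\ell}{\ell}$ pipe dreams.
This number is~$r^\ell/\ell!$ times a factor between~$(1-\ell/r)^\ell$ and~$(1+(n+\ell)/r)^\ell$.
For~$r:=\lceil20\,\ell(n+\ell)/\eps\rceil$, this factor lies within~$1\pm\eps/10$.
It remains to apply Corollary~\ref{coro:pipeDreams} and Theorem~\ref{thm:counting} to~$w'$ with accuracy~$\eps/2$.
\end{proof}

\section{Further topics}
\label{sec:further}

We finally translate our results to two families of geometric graphs (Section~\ref{subsec:graphs}), and show that they do not extend to arbitrary words (Section~\ref{subsec:nonreduced}).

\subsection{Multitriangulations and pseudotriangulations}
\label{subsec:graphs}

Let~$n\ge2k+2$.
A \defn{$k$-triangulation} of the convex $n$-gon is a maximal set of diagonals no~$k+1$ of which pairwise cross.
Up to cone points, the $k$-triangulations form the same complex as the reduced pipe dreams of the permutation~$[1,\dots,k,n-k,\dots,k+1]$, and their flip graph is regular of degree~$k(n-2k-1)$~\cite{PP12,Stu11}.

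\begin{corollary}
For any~$k$, the flip graph on the $k$-triangulations of the $n$-gon has edge expansion at least~$1/(4n^2)$, and its lazy simple random walk mixes in~$O(k^2n^8)$ steps.
\end{corollary}

\begin{proof}
The expansion is given by Corollary~\ref{coro:pipeDreams}.
The conductance is thus at least~$1/(8kn^3)$, and there are at most~$2^{n^2}$ states.
We conclude as in Theorem~\ref{thm:mixing}.
\end{proof}

Consider now~$m\ge3$ points in general position in the plane, with abscissae~$\tau_1<\dots<\tau_m$.
Sorting the segments between them by slope gives a reduced word~$Q$ of~$w_\circ$, whose $j$th letter corresponds to the segment joining the points~$a_j$ and~$b_j$.
By~\cite{PP12}, the facets of~$\SC(Q,[1,m-1,\dots,2,m])$ are the pointed pseudotriangulations of the point set.
Theorem~\ref{thm:mixing} then reads as follows.

\begin{corollary}
Assume that the abscissae are integers in~$[0,H]$, and weight each pointed pseudotriangulation by the inverse of the product of the horizontal lengths of its edges.
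Then the flip walk for this distribution mixes in time polynomial in~$m$ and~$H$.
\end{corollary}

\begin{remark}
In this example the chambers are the subsets cut off by lines, and~$\kappa_S$ counts the edges crossing such a line.
This is the counterpart of the incompatibility degree with a fixed wiggly arc in~\cite{BP24}.
The piecewise linear homeomorphisms between the pseudotriangulation complexes of different point sets, including the collinear one, are constructed in~\cite{BDL25}.
\end{remark}

\subsection{Non-reduced words}
\label{subsec:nonreduced}

Repeating letters amounts to choosing arbitrary weights instead of root weights, and this creates bottlenecks.

\begin{proposition}
\label{prop:slow}
For any~$n\ge2$, there is a word of length~$O(n^2)$ with a subword complex whose flip graph has edge expansion~$O(n^22^{-n})$.
\end{proposition}

\begin{proof}
Label the vertices of a convex $(2n+2)$-gon by~$N,A_1,\dots,A_n,S,B_n,\dots,B_1$ in cyclic order, and consider the disjoint triangulations
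\begin{align*}
T_1&:=\{NA_i\mid2\le i\le n\}\cup\{NS\}\cup\{SB_i\mid1\le i<n\},\\
T_2&:=\{A_iB_i\mid1\le i\le n\}\cup\{A_iB_{i+1}\mid1\le i<n\}.
\end{align*}
Each has~$2n-1$ diagonals, and each diagonal~$A_iB_{i'}$ of~$T_2$ crosses~$n-i+i'\ge n$ diagonals of~$T_1$.
Call \defn{expensive} the diagonals outside~$T_1\cup T_2$, and let~$D$ be their number.

Start from the subword complex encoding the triangulations of this polygon (Section~\ref{subsec:graphs} with~$k=1$), and replace the letter of each expensive diagonal by~$32$ consecutive copies.
A reduced subword uses at most one copy of each letter.
Each new facet thus projects to a triangulation, and each flip projects to a flip or to an equality.
A triangulation with~$e$ expensive diagonals has~$32^{D-e}$ preimages.

Let~$\cA$ be the set of facets whose triangulation is disjoint from~$T_2$.
The preimages of~$T_1$ and~$T_2$ show that~$\cA$ and its complement both have at least~$32^D$ elements.
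A flip leaving~$\cA$ creates a diagonal of~$T_2$.
The~$2n-2$ diagonals that it preserves do not cross this diagonal, so that at most~$n-1$ of them are in~$T_1$, and at least~$n-1$ are expensive.
As there are at most~$16^n$ triangulations and~$O(n^2)$ flips at each facet, we get~$|\partial\cA|=O(n^2\,16^n\,32^{D-n+1})=O(n^22^{-n})\cdot32^D$.
\end{proof}

We close with two questions.
The associahedron has edge expansion~$n^{-1/2}$ up to a logarithmic factor~\cite{EF23}, which leaves a gap with Corollary~\ref{coro:pipeDreams}.

\begin{question}
What is the smallest edge expansion of the flip graph on the reduced pipe dreams of a permutation of~$[n]$?
\end{question}

Moreover, the uniform distribution on pointed pseudotriangulations is not given by root weights in general, so that it lies between Theorem~\ref{thm:mixing} and Proposition~\ref{prop:slow}.

\begin{question}
Does the uniform flip walk on the pointed pseudotriangulations of a planar point set always mix in polynomial time?
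\end{question}

\end{document}
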